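\documentclass[12pt]{amsart}
\usepackage{amssymb,bm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\cc}{\curvearrowright}
\newcommand{\Sub}{\mathrm{Sub}}
\newcommand{\COS}{\mathrm{COS}}
\newcommand{\lev}{\mathrm{lev}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\re}{\mathrm{Re}}

\begin{document}
\title[Weak equivalence and maximal complexity]{Weak equivalence and maximal complexity of measure preserving actions}
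\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Tucker-Drob proved that isomorphism, weak isomorphism and unitary equivalence cannot be classified by countable structures inside the weak equivalence class of a free measure preserving action. We remove the freeness assumption and find the exact complexity of the first two relations. Let $\bm{a}$ be any measure preserving action of a countable group. If the infinite orbits of $\bm{a}$ have positive total measure, then on the weak equivalence class of $\bm{a}$ isomorphism is a complete orbit equivalence relation, weak isomorphism is a complete analytic equivalence relation, and unitary equivalence is at least as complex as equivalence of measures. Otherwise all three relations are smooth. The proof uses Poisson extensions of $\bm{a}$ to reproduce, inside the class of $\bm{a}$, the isomorphism and factor relations for the ergodic actions of an arbitrary locally finite group.
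\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Throughout, $\Gamma$ is a countable group, and $\bm{a}=\Gamma\cc (X,\mu)$ and $\bm{b}=\Gamma\cc (Z,\eta)$ are measure preserving actions on standard probability spaces. Following Kechris \cite{Ke10}, we say that $\bm{a}$ is \emph{weakly contained} in $\bm{b}$, and write $\bm{a}\prec\bm{b}$, if for every finite Borel partition $(A_i)$ of $X$ and every finite $F\subseteq\Gamma$, the array $(\mu(\gamma A_i\cap A_j))_{\gamma\in F,\,i,j}$ is a limit of arrays $(\eta(\gamma B_i\cap B_j))_{\gamma\in F,\,i,j}$ coming from Borel partitions of $Z$. Mutual weak containment is called \emph{weak equivalence} and is denoted by $\sim$. We write $[\bm{a}]$ for the weak equivalence class of $\bm{a}$ in the Polish space $A(\Gamma,X,\mu)$ of actions on $(X,\mu)$.

We study three equivalence relations on $[\bm{a}]$. The first is isomorphism, $\cong$. Write $\bm{a}\sqsubseteq\bm{b}$ if $\bm{a}$ is a factor of $\bm{b}$. The second relation, \emph{weak isomorphism} $\cong^w$, holds when each action is a factor of the other. The third, \emph{unitary equivalence} $\cong^{\mc{U}}$, holds when the Koopman representations on the functions of mean zero are equivalent. Tucker-Drob \cite[Theorem 1.7]{TD} showed that if $\Gamma$ is infinite and $\bm{a}$ is free, then none of the three admits classification by countable structures on $[\bm{a}]$; see also the survey \cite[\S3.3]{BuK}. In \cite[\S6.2]{TD} he asked for an extension to actions that are not free.

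Our main theorem gives this extension under the weakest possible hypothesis, and with a stronger conclusion. A binary relation $E$ is \emph{Borel reducible} to $E'$ if there is a Borel map $f$ with $xEy\Leftrightarrow f(x)E'f(y)$. A relation is \emph{complete} for a class if it belongs to the class and every member of the class is Borel reducible to it. By an \emph{orbit equivalence relation} we mean one induced by a Borel action of a Polish group on a standard Borel space. \emph{Measure equivalence} is mutual absolute continuity of Borel probability measures on $2^\N$.

\begin{theorem}\label{thm:main}
Let $\bm{a}$ be a measure preserving action of a countable group, and suppose that the union of its infinite orbits has positive measure.
\begin{enumerate}
\item Isomorphism on $[\bm{a}]$ is a complete orbit equivalence relation.
\item The factor relation on $[\bm{a}]$ is a complete analytic quasi-order, and weak isomorphism on $[\bm{a}]$ is a complete analytic equivalence relation.
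\item Measure equivalence is Borel reducible to unitary equivalence on $[\bm{a}]$.
\end{enumerate}
If $\bm{a}$ is ergodic, or weakly mixing, then the reductions can be chosen so that all of their values have the same property.
\end{theorem}

Measure equivalence does not admit classification by countable structures \cite{KS}, so the same is true of each of the three relations. Theorem \ref{thm:main} therefore contains \cite[Theorem 1.7]{TD}. It also shows that $\cong$ and $\cong^w$ are not Borel on $[\bm{a}]$. Finally, an action that is weakly rigid in the sense of Ab\'ert and Elek \cite{AE}, meaning that $[\bm{a}]$ is a single isomorphism class, must have almost all of its orbits finite.

The remaining actions lie at the opposite extreme. An equivalence relation is \emph{smooth} if it is Borel reducible to equality on a Polish space.

\begin{theorem}\label{thm:finite}
If almost every orbit of $\bm{a}$ is finite, then $\cong$, $\cong^w$ and $\cong^{\mc{U}}$ are smooth on $[\bm{a}]$, and the first two coincide there.
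\end{theorem}

Parts (1) and (2) of Theorem \ref{thm:main} give the exact complexity. Part (3) is the best bound that holds for all groups, since for abelian $\Gamma$ the spectral theorem reduces $\cong^{\mc{U}}$ to measure equivalence. We do not determine the complexity of $\cong^{\mc{U}}$ on $[\bm{a}]$ for general $\Gamma$. For arbitrary representations of the free group $F_\infty$, unitary equivalence is strictly more complex than measure equivalence \cite{Wa}.

Most earlier work concerns isomorphism on the space of all ergodic actions of a group. Classification by countable structures was ruled out in \cite{Hj}, \cite{FW04} and \cite{Ke10}; see also \cite{KLP}. Foreman, Rudolph and Weiss \cite{FRW} showed that isomorphism of ergodic $\Z$-actions is not Borel, and graph isomorphism is known to reduce to isomorphism of transformations (see \cite{Fo}). Non-Borelness was extended to a class of non-amenable groups by Epstein and T\"ornquist \cite{ET}, to all non-amenable groups by Gardella and Lupini \cite{GL}, and to groups that surject onto $\Z$ by Foreman and Weiss \cite{FW25}. The free actions of an infinite amenable group form a single weak equivalence class, so for amenable groups these theorems also give information about that class. Beyond this case they do not prescribe the weak equivalence class, and they do not give completeness under Borel reducibility of equivalence relations.

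The core of the paper is the following transfer theorem, proved in \S\ref{sec:transfer}.

\begin{theorem}\label{thm:transfer}
Let $\bm{a}$ be as in Theorem \ref{thm:main}. Let $\Lambda$ be a countable locally finite group and let $Y$ be a standard Borel $\Lambda$-space. There is a Borel map $\nu\mapsto\bm{b}_\nu$, from the ergodic $\Lambda$-invariant probability measures on $Y$ to $[\bm{a}]$, such that
\[
(Y,\nu')\cong(Y,\nu)\ \Leftrightarrow\ \bm{b}_{\nu'}\cong\bm{b}_\nu,
\qquad
(Y,\nu')\sqsubseteq(Y,\nu)\ \Leftrightarrow\ \bm{b}_{\nu'}\sqsubseteq\bm{b}_\nu .
\]
Here the left sides refer to $\Lambda$-actions. If $\bm{a}$ is ergodic, or weakly mixing, then so is every $\bm{b}_\nu$.
\end{theorem}

The action $\bm{b}_\nu$ is constructed in \S\ref{sec:poisson}. It places on each infinite orbit of $\bm{a}$ a Poisson process of sparse infinite clusters, marked by points of $Y$. With finite clusters the extension would be a random Bernoulli shift, so Tucker-Drob's absorption theorem \cite[Theorem 1.5]{TD} keeps $\bm{b}_\nu$ in $[\bm{a}]$. This is the role that theorem plays in \cite{TD}.

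The difficulty is that a factor map between two such extensions need not respect the base $\bm{a}$, about which we know nothing. To deal with this we give each cluster a color from a Cantor set, and we let the color determine the scales at which the cluster branches. Colors can then be detected by elements of the group algebra. This forces a factor map to match clusters of equal color. It requires finite subsets of $\Gamma$ of very small $L^1$-norm with respect to the trace of an invariant random subgroup, which we produce in \S\ref{sec:singular}.

Several ingredients have classical sources. The clusters are a form of the $(C,F)$-construction (see \cite{Da}). The use of $L^1$-norms of Riesz products to obtain singular spectrum goes back to Bourgain \cite{Bo}. The principle that spectral singularity forces maps between Poisson suspensions to come from the base appears in the work of Roy \cite{Roy} and Parreau--Roy \cite{PR}.

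In \S\ref{sec:lf} we supply the actions of locally finite groups to which Theorem \ref{thm:transfer} is applied, and we finish the proof of Theorem \ref{thm:main}. Theorem \ref{thm:finite} is proved in \S\ref{sec:finite}. An appendix contains a coding of Polish group actions used in \S\ref{sec:lf}.

\section{Preliminaries and notation}

\subsection{Actions and types}\label{subsec:types}
Let $\Sub(\Gamma)$ be the space of subgroups of $\Gamma$, and let $\Gamma_x$ be the stabilizer of $x$. The \emph{type} of $\bm{a}$ is the law $\theta$ of $\Gamma_x$, a conjugation invariant probability measure on $\Sub(\Gamma)$. The type is constant on $[\bm{a}]$, and $[\bm{a}]$ is a $G_\delta$ subset of $A(\Gamma,X,\mu)$; see \cite{AE} and \cite[\S5.2]{TD}. Thus $\cong$ on $[\bm{a}]$ is the orbit equivalence relation of an action of $\mathrm{Aut}(X,\mu)$ on a Polish space. The relation $\sqsubseteq$ is analytic, because the embeddings of the measure algebra into itself form a Polish space. So only the lower bounds in Theorem \ref{thm:main} require proof.

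If $\Phi$ is a factor map between two actions of the same type, then
\begin{equation}\label{eq:stab}
\Gamma_{\Phi(x)}=\Gamma_x\quad\text{almost surely.}
\end{equation}
Indeed $\Gamma_x\subseteq\Gamma_{\Phi(x)}$, and each $\gamma$ lies in the two groups with the same probability.

A \emph{Bernoulli extension} of $\bm{a}$ is the action on pairs $(x,f)$, where $x$ has law $\mu$ and $f$ assigns i.i.d.\ labels from a fixed standard probability space to the cosets $Q\in\Gamma_x\backslash\Gamma$. The action is $\gamma(x,f)=(\gamma x,\,Q\mapsto f(\gamma^{-1}Q))$.

\begin{theorem}[{\cite[Theorem 1.5]{TD}}]\label{thm:TD}
If $\mu$ is non-atomic, then every Bernoulli extension of $\bm{a}$ is weakly equivalent to $\bm{a}$.
\end{theorem}

Our reductions will be given as Borel families of non-atomic invariant probability measures on one standard Borel $\Gamma$-space. Embed that space in $[0,1]$ and apply distribution functions. This turns such a family into a Borel family of isomorphic actions on any prescribed non-atomic standard probability space. We ignore null sets where this is harmless.

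\subsection{The trace of a type}
Fix a type $\theta$ and put
\[
\tau(\gamma)=\theta(\{H:\gamma\in H\}).
\]
Let $\COS(\Gamma)$ be the space of all cosets of subgroups of $\Gamma$, with the measure $\ell(B)=\int|B\cap(H\backslash\Gamma)|\,d\theta(H)$. Both left and right translations preserve $\ell$, and
\begin{equation}\label{eq:cosets}
\ell(\{Q:\gamma,\delta\in Q\})=\tau(\delta\gamma^{-1}).
\end{equation}
Hence $\tau$ is a nonnegative, positive definite, conjugation invariant function. Let $(M,\tau)$ be the tracial von Neumann algebra that it generates, with norms $\|z\|_1=\tau(|z|)$ and $\|z\|_2=\tau(z^*z)^{1/2}$. We use the same letter for $z=\sum z_\gamma\gamma\in\C\Gamma$ and for its image in $M$. Put $\|z\|_{\ell^1}=\sum|z_\gamma|$, and $z(Q)=\sum_{\gamma\in Q}z_\gamma$ for a coset $Q$. Then
\[
(z\delta)(Q)=z(Q\delta^{-1}),\qquad \int|z(Q)|^2\,d\ell(Q)=\|z\|_2^2 .
\]

\subsection{Poisson processes}\label{subsec:poisson}
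Let $\Pi$ be a Poisson process whose intensity $m$ is a non-atomic $\sigma$-finite measure on a standard Borel space. We regard $\Pi$ as a random countable set. The following facts can be found in \cite[Chapters 4 and 18]{LP}. For $g\in L^1(m)\cap L^2(m)$, the sum $\sum_{\omega\in\Pi}g(\omega)$ has mean $\int g\,dm$ and variance $\int|g|^2\,dm$. For nonnegative $G$ we have the \emph{Mecke formula}
\[
\E\sum_{\omega\in\Pi}G(\Pi,\omega)=\E\int G(\Pi\cup\{\omega\},\omega)\,dm(\omega),
\]
and for bounded $G$ we have the \emph{Poincar\'e inequality}
\[
\mathrm{Var}\,G(\Pi)\le\E\int|G(\Pi\cup\{\omega\})-G(\Pi)|^2\,dm(\omega).
\]
Finally, the $L^2$-space of $\Pi$ is isomorphic to the symmetric Fock space of $L^2(m)$, naturally with respect to isomorphisms of measure spaces.

\section{Separated sets of small $L^1$-norm}\label{sec:singular}

In this section $\theta$ concentrates on subgroups of infinite index. For finite $F\subseteq\Gamma$ and $\eta>0$, call $\gamma$ \emph{$(F,\eta)$-remote} if $\tau(f\gamma^{\pm1})<\eta$ for all $f\in F$. Call a finite set $C$ \emph{$(F,\eta)$-separated} if $c'c^{-1}$ is $(F,\eta)$-remote for all distinct $c,c'\in C$. The phrase ``there are arbitrarily remote elements'' with some property means that there is one for every $(F,\eta)$, and likewise for separated sets.

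Right translation on $L^2(\ell)$ has no nonzero invariant vector, since almost every $H\backslash\Gamma$ is infinite. So $0$ lies in the closed convex hull of the vectors $\xi_\gamma=1_{\{Q:\gamma\in Q\}}$. Since $\langle\xi_\gamma,\sum_{f\in F}\xi_{f^{-1}}\rangle=\sum_{f\in F}\tau(f\gamma)$, there are arbitrarily remote elements. By the trace property and induction, there are arbitrarily separated sets of any given size. A sufficiently remote element lies outside any given finite set. It also makes $|\tau(y\gamma^{\pm1})|$ as small as we wish for a given $y\in M$, because $\C\Gamma$ is $\|\cdot\|_2$-dense in $M$.

\begin{proposition}\label{prop:singular}
For every $\delta>0$ there is $L$ such that there are arbitrarily separated sets $C\ni e$ with $|C|\le L$ and $\|\sum_{c\in C}c\|_1<\delta|C|^{1/2}$.
\end{proposition}

\begin{proof}
Write $\re(y)=(y+y^*)/2$. For $U=\{1\}$ and for $U=U_4=\{\pm1,\pm i\}$, consider the following statements.
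\begin{itemize}
\item[(A$_U$)] For every $t>0$ there is $\kappa>0$ with the following property. For each projection $q\in M$ with $\tau(q)\ge t$, there are arbitrarily remote $\gamma$ such that $\|q\,\re(u\gamma)\,q\|_2\ge\kappa$ for some $u\in U$.
\item[(B$_U$)] For every $\delta>0$ there is $L$ such that there are arbitrarily separated $C\ni e$ with $|C|\le L$ and $\|\sum_{c\in C}u_cc\|_1<\delta|C|^{1/2}$ for some coefficients $u_c\in U$.
\end{itemize}
We prove (A$_{U_4}$), then (A$_U$)$\Rightarrow$(B$_U$), and then (B$_{U_4}$)$\Rightarrow$(A$_{\{1\}}$). Together these give (B$_{\{1\}}$), which is the proposition.

(A$_{U_4}$): Take a separated set $C$ of size $k\ge2/t$ and let $y=\sum_{c\in C}c^{-1}qc$. Then $\tau(y^2)\ge k^2\tau(q)^2$, and the diagonal terms contribute $k\tau(q)\le k^2\tau(q)^2/2$. So for some $\gamma=c'c^{-1}$ with $c\ne c'$ we have $\|q\gamma q\|_2^2=\tau(q\gamma q\gamma^{-1})\ge t^2/2$. The real or the imaginary part of $q\gamma q$ then has $2$-norm at least $t/2$.

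(A$_U$)$\Rightarrow$(B$_U$): Take $\kappa$ for $t=\delta^2/8$, an integer $k>40/(\delta\kappa^2)$, and $L=2^k$. Fix $(F,\eta)$ with $e\in F$ and $\eta\le1/L$. Suppose that $C$ is $(F,\eta)$-separated, that $|C|\le L$, and that $B=|C|^{-1/2}\sum u_cc$ has $\|B\|_1\ge\delta$. Put $b=|B|$ and $q=1_{[\delta/2,\infty)}(b)$. Since $\|b\|_2^2\le1+|C|\eta\le2$ and $\delta\le\delta/2+\|b\|_2\tau(q)^{1/2}$, we have $\tau(q)\ge t$.

Take $\gamma$ and $u$ from (A$_U$). Let $x=\re(u\gamma)$ and $v=(1+u\gamma)/\sqrt2$, so that $vv^*=1+x$. Choose a unitary $w\in M$ with $\tau(bvw^*)=\|bv\|_1=\|Bv\|_1$. From $x=(v-w)v^*+w(v-w)^*$ we get $\kappa\le\|qxq\|_2\le3\|q(v-w)\|_2$. Therefore
\[
2\|B\|_1+\tau(bx)-2\|Bv\|_1=\|b^{1/2}(v-w)\|_2^2\ge\frac{\delta}{2}\|q(v-w)\|_2^2\ge\frac{\delta\kappa^2}{18}.
\]
If $\gamma$ is sufficiently remote, then $\|Bv\|_1\le\|B\|_1-\delta\kappa^2/40$, and $C\cup C\gamma$ is an $(F,\eta)$-separated set of size $2|C|$. The element $Bv$ is a normalized sum over this set with coefficients in $U$. Starting from $C=\{e\}$ and $B=1$, we reach $\|B\|_1<\delta$ after at most $k$ doublings.

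(B$_{U_4}$)$\Rightarrow$(A$_{\{1\}}$): Take $L$ for $\delta=t/8$, and let $B=|C|^{-1/2}\sum u_cc$ be as in (B$_{U_4}$). Let $\bar B$ have the complex conjugate coefficients. Since $\tau$ is real on $\Gamma$, the elements $BB^*$ and $\bar B\bar B^*$ have the same moments, so $\|\bar B\|_1<\delta$ as well. Let
\[
p=q\wedge1_{[0,1/2]}(|B^*|)\wedge1_{[0,1/2]}(|\bar B^*|).
\]
Then $\tau(p)\ge t-4\delta=t/2$. The element
\[
y=1-\tfrac12(BB^*+\bar B\bar B^*)=-\frac1{|C|}\sum_{c\ne c'}\re(u_{c'}\ol{u_c})\,\re(c'c^{-1})
\]
satisfies $pyp\ge\frac34p$, so $\|qyq\|_2\ge\sqrt t/2$. Hence $\|q\,\re(c'c^{-1})\,q\|_2\ge\sqrt t/(2L)$ for some distinct $c,c'\in C$.
\end{proof}

\section{Poisson extensions}\label{sec:poisson}

In this section almost every orbit of $\bm{a}=\Gamma\cc(X,\mu)$ is infinite, and $\theta$ is the type of $\bm{a}$. We also fix a countable locally finite group $\Lambda$ and a standard Borel $\Lambda$-space $Y$.

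\subsection{Parameters}
Let $T=2^\N\times2^\N$, and call its elements $t=(r,r')$ \emph{colors}. Choose clopen sets $E_3,E_6,E_9,\dots$ so that each clopen subset of $T$, including $\varnothing$, occurs infinitely often. A limit \emph{along $E$} is a limit as $n\to\infty$ through the multiples of $3$ with $E_n=E$.

For $n\ge1$ we choose finite sets $C_n\ni e$ with at least two elements, finite symmetric sets $F_n$ with union $\Gamma$, and self-adjoint elements $z_n\in\C\Gamma$. Put $F_0=W_0=D_0=\{e\}$, $L_0=1$, $z_0=0$, and
\begin{gather*}
W_n=C_1\cdots C_n,\qquad L_n=|C_1|\cdots|C_n|,\qquad B_n=|C_n|^{-1/2}\sum_{c\in C_n}c,\\
D_n=\{w'c'c^{-1}w^{-1}: w,w'\in W_{n-1},\ c,c'\in C_n,\ c\ne c'\}.
\end{gather*}
We require the following.
\begin{itemize}
\item[(C1)] $F_n\supseteq(F_{n-1}\cup D_{n-1}\cup\supp\,z_{n-1})^3$.
\item[(C2)] $L_n\,(1+\max_{j<n}\|z_j\|_{\ell^1})^2\sum_{\gamma,\delta\in F_n}\sum_{\alpha\in D_n}\tau(\gamma\alpha\delta)\le2^{-n}$.
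\item[(C3)] If $3\nmid n$, then $|C_n|=2$ and $z_n=0$. If $3\mid n$, then
\[
L_{n-1}\|z_n\|_2^2\le1/n,\qquad L_{n-1}^2\|(1-z_n)wB_n\|_2^2\le1/n\quad(w\in W_{n-1}).
\]
\end{itemize}
These choices are made recursively. Once $F_n$ is fixed, (C2) holds for every sufficiently separated $C_n$ of bounded size. When $3\mid n$, take $C_n$ from Proposition \ref{prop:singular} with $\delta=1/(2nL_{n-1}^2)$. The projection $q=1_{(1,\infty)}(|B_n^*|)$ has $\tau(q)\le\delta$ and $\|(1-q)B_n\|_2^2\le\delta$. So $p=\bigvee_{w\in W_{n-1}}wqw^{-1}$ has $\tau(p)\le L_{n-1}\delta$ and $\|(1-p)wB_n\|_2^2\le\delta$ for $w\in W_{n-1}$. Any self-adjoint $z_n\in\C\Gamma$ close enough to $p$ in $\|\cdot\|_2$ satisfies (C3).

We also need a sequence $s_1,s_2,\dots$ in $\Lambda$ with the following property.
\begin{itemize}
\item[(C4)] Let $\xi_1,\xi_2,\dots$ be independent bits of mean $1/6$. Almost surely, for every $s\in\Lambda$ there are infinitely many $k$ with $s_1^{\xi_1}\cdots s_{k-1}^{\xi_{k-1}}=e$ and $s_k=s$.
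\end{itemize}
Write $\Lambda$ as the union of finite groups $\Lambda_1\subseteq\Lambda_2\subseteq\cdots$. Run through a list of $\Lambda_1$ a total of $2n_1$ times, then through a list of $\Lambda_2$ a total of $2n_2$ times, and so on. Consider two consecutive runs through $\Lambda_j$. Given the past, with probability at least $6^{-2|\Lambda_j|}$ the only nonzero bit in these runs occurs in the first run, at the inverse of the product accumulated so far. The product is then $e$ throughout the second run. If $n_j$ grows fast enough, (C4) follows from the Borel--Cantelli lemma.

\subsection{Clusters}
Let $\mathbf{C}$ be the set of all $c=(t,c_1,c_2,\dots)\in T\times\prod_nC_n$ such that, for every $k\ge1$, at least one of $c_{3k-2}$ and $c_{3k-1}$ equals $e$. Thus the \emph{$k$-th pair} $(c_{3k-2},c_{3k-1})$ has three possible values. Given a probability measure $\sigma$ on $T$, let $\rho$ be the measure on $\mathbf{C}$ under which $t$ has law $\sigma$, each pair and each $c_{3k}$ is uniformly distributed, and all of these are independent.

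Write $c\approx c'$ if $c$ and $c'$ have the same color $t$, differ in only finitely many coordinates, and satisfy $c_n=c'_n$ whenever $3\mid n$ and $t\notin E_n$. The \emph{level} $\lev(c',c)$ is then the largest index at which they differ, or $0$ if $c=c'$. For $c$ of color $(r,r')$ put
\[
\varepsilon_k(c)=\begin{cases}1&\text{if }c_{3k-1}\ne e,\\0&\text{otherwise,}\end{cases}
\qquad h_k(c)=s_1^{r_1\varepsilon_1(c)}\cdots s_k^{r_k\varepsilon_k(c)}.
\]
For $c\approx c'$, the expressions
\[
\alpha(c',c)=(c'_1\cdots c'_n)(c_1\cdots c_n)^{-1}\in\Gamma,\qquad\beta(c',c)=h_n(c')h_n(c)^{-1}\in\Lambda
\]
do not depend on $n$ once $n$ is large. They are cocycles, and $\alpha(c',c)\in D_{\lev(c',c)}$.

Let $\tilde\Omega=\COS(\Gamma)\times\mathbf{C}\times Y$, with $\Gamma$ acting by left translation on the first coordinate. Define a $\Gamma$-invariant equivalence relation $R$ on $\tilde\Omega$ by
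\[
(Q,c,y)\ R\ \big(Q\alpha(c',c)^{-1},\,c',\,\beta(c',c)y\big)\qquad(c'\approx c).
\]
Let $R_n$ be the subrelation given by $\lev(c',c)\le n$. Its classes have at most $L_n$ elements.

Fix a $\Lambda$-invariant probability measure $\nu$ on $Y$. Let $\tilde m_H$ be the product of counting measure on $H\backslash\Gamma$ with $\rho\times\nu$, and let $\tilde m=\int\tilde m_H\,d\theta=\ell\times\rho\times\nu$. The relation $R$ preserves each $\tilde m_H$. For finite $F\subseteq\Gamma$ put $U_F=\{(Q,c,y):Q\cap F\ne\varnothing\}$.

\begin{lemma}\label{lem:tail}
Let $g$ be a Borel function on $\tilde\Omega$ that vanishes off $U_{F_{n+1}}$ and satisfies $|g|\le1+\|z_n\|_{\ell^1}$. Then
\[
\int\sum_{q'\in[q]_R\setminus[q]_{R_n}}|g(q)g(q')|\,d\tilde m(q)\le2^{-n}.
\]
\end{lemma}

\begin{proof}
Fix $c$ and $j>n$. There are at most $L_j$ points $c'$ with $\lev(c',c)=j$, and for each of them $\alpha=\alpha(c',c)$ lies in $D_j$. By \eqref{eq:cosets}, the set of $Q$ such that both $Q$ and $Q\alpha^{-1}$ meet $F_j$ has measure at most $\sum_{\gamma,\delta\in F_j}\tau(\delta\alpha\gamma^{-1})$. By (C2), level $j$ contributes at most $2^{-j}$.
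\end{proof}

Taking $g=1_{U_{F_{n+1}}}$, we see that the $R$-class of almost every point meets each $U_F$ in a finite set. We call an $R$-class with this property a \emph{cluster}. The clusters admit a Borel transversal, so they form a standard Borel $\Gamma$-space $\Omega$. This space does not depend on $\sigma$ or $\nu$. Every cluster has a color, and we write $\Omega_E$ for the set of clusters with color in $E$.

Let $m_H$ be the measure on $\Omega$ obtained by restricting $\tilde m_H$ to a Borel transversal, and let $m=\int m_H\,d\theta$. These measures do not depend on the transversal. Each $m_H$ is non-atomic, and $\gamma_*m_H=m_{\gamma H\gamma^{-1}}$. Put $\hat g(\omega)=\sum_{q\in\omega}g(q)$, so that $\int\hat g\,dm_H=\int g\,d\tilde m_H$. For $g$ as in Lemma \ref{lem:tail} we obtain
\begin{equation}\label{eq:basic}
\begin{split}
\int|\hat g|^2\,dm&=\int\ol{g(q)}\sum_{q'\in[q]_R}g(q')\,d\tilde m(q)\\
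&\le\int\frac1{|[q]_{R_n}|}\Big|\sum_{q'\in[q]_{R_n}}g(q')\Big|^2d\tilde m(q)+2^{-n}.
\end{split}
\end{equation}
Suppose in addition that $3\mid n$ and that $g$ vanishes on the colors in $E_n$. The $R_n$-classes that matter then have at most $L_{n-1}$ elements, and Cauchy--Schwarz gives
\begin{equation}\label{eq:inactive}
\int|\hat g|^2\,dm\le L_{n-1}\int|g|^2\,d\tilde m+2^{-n}.
\end{equation}

\begin{definition}
The action $\bm{b}(\sigma,\nu)$ is the diagonal action of $\Gamma$ on pairs $(x,\Pi)$, where $x$ has law $\mu$ and, given $x$, the set $\Pi\subseteq\Omega$ is a Poisson process of intensity $m_{\Gamma_x}$.
\end{definition}

The stabilizer of $(x,\Pi)$ is $\Gamma_x$. The set $\Pi$ is determined by its union $\tilde\Pi\subseteq\tilde\Omega$, which almost surely meets each $U_F$ in a finite set. Let $\mc{N}$ be the standard Borel space of all subsets of $\tilde\Omega$ with this finiteness property. Then $\bm{b}(\sigma,\nu)$ is given by a non-atomic invariant measure on $X\times\mc{N}$, which depends in a Borel way on $(\sigma,\nu)$.

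\begin{proposition}\label{prop:weq}
$\bm{b}(\sigma,\nu)\sim\bm{a}$.
\end{proposition}

\begin{proof}
Since $\bm{a}$ is a factor of $\bm{b}=\bm{b}(\sigma,\nu)$, we only need $\bm{b}\prec\bm{a}$. Define an action $\bm{b}_n$ on $X\times\mc{N}$ in the same way, with $R_n$ in place of $R$. The relation $R_n$ has a Borel transversal of the form $\COS(\Gamma)\times Z_n$, with $Z_n\subseteq\mathbf{C}\times Y$. So the Poisson process of $R_n$-classes is a family of i.i.d.\ Poisson processes on $Z_n$, indexed by $\Gamma_x\backslash\Gamma$. Thus $\bm{b}_n$ is a Bernoulli extension of $\bm{a}$, and $\bm{b}_n\prec\bm{a}$ by Theorem \ref{thm:TD}.

Fix a finite set $F$ and condition on $x$, with $H=\Gamma_x$. The nonempty sets $\omega\cap U_F$, for $\omega\in\Pi$, form a Poisson process with the finite intensity
\[
\int_{U_F}\frac{\delta_{[q]_R\cap U_F}}{|[q]_R\cap U_F|}\,d\tilde m_H(q).
\]
The same formula with $R_n$ holds for $\bm{b}_n$. For almost every $q$ we have $[q]_{R_n}\cap U_F=[q]_R\cap U_F$ when $n$ is large. So the intensities converge in total variation, and hence so do the laws of the Poisson processes.

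It follows that the measures of $\bm{b}_n$ converge to that of $\bm{b}$ on every Borel set that depends only on $x$ and on $\tilde\Pi\cap U_F$ for some $F$. These sets form a $\Gamma$-invariant generating algebra. Since $\bm{b}_n\prec\bm{a}$ for every $n$, we get $\bm{b}\prec\bm{a}$.
\end{proof}

\subsection{Detecting colors}
Write $\bm{b}=\bm{b}(\sigma,\nu)$, and let $\C\Gamma$ act on $L^2(\bm{b})$ through the Koopman representation. For clopen $E\subseteq T$, let $\mc{F}_E$ be the invariant $\sigma$-algebra generated by $x$ and $\Pi\cap\Omega_E$. For finite $F\subseteq\Gamma$, let $A=A_{E,F}$ be the set of clusters that meet $U_F$ and have color outside $E$.

Call a bounded function $\zeta$ \emph{$(E,F)$-local} if it depends only on $x$, $\Pi\cap\Omega_E$ and $\Pi\cap A$, and satisfies $\E[\zeta\mid\mc{F}_E]=0$. As $F$ varies, these functions are dense in $L^2(\bm{b})\ominus L^2(\mc{F}_E)$. For $\gamma,\delta\in\Gamma$ they satisfy
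\begin{equation}\label{eq:cov}
\big|\E[\,\gamma\zeta\cdot\ol{\delta\zeta}\mid x\,]\big|\le2\|\zeta\|_\infty^2\,m_{\Gamma_x}(\gamma A\cap\delta A).
\end{equation}
To see this, condition on $\mc{F}_E$ and evaluate $\gamma\zeta$ after deleting the clusters in $\gamma A\cap\delta A$. The result is independent of the centered variable $\delta\zeta$. It differs from $\gamma\zeta$ with probability at most $m_{\Gamma_x}(\gamma A\cap\delta A)$.

Call a bounded Borel function $f$ on $\mathbf{C}\times Y$ \emph{cylindrical} if it depends only on $t$, $y$ and finitely many of the $c_n$. For such $f$ put
\[
v_f(x,\Pi)=\sum_{(Q,c,y)\in\tilde\Pi,\ e\in Q}f(c,y)-\int f\,d(\rho\times\nu).
\]

\begin{lemma}\label{lem:tests}
Let $E\subseteq T$ be clopen. The following hold in $L^2(\bm{b})$, with limits taken along $E$.
\begin{enumerate}
\item If $\zeta$ is $(E,F)$-local, then $z_n\zeta\to0$.
\item If $f$ is cylindrical and vanishes on the colors in $E$, then $z_nv_f\to0$.
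\item If $f$ is cylindrical and vanishes on the colors outside $E$, then $z_nv_f\to v_f$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1): Condition on $x$, let $H=\Gamma_x$, and choose $\gamma_Q\in Q$ for each $Q\in H\backslash\Gamma$. As $H$ fixes $(x,\Pi)$, we have $z_n\zeta=\sum_Qz_n(Q)\,\gamma_Q\zeta$. By \eqref{eq:cov},
\[
\|z_n\zeta\|^2\le2\|\zeta\|_\infty^2\iint\Big(\sum_{Q\in H\backslash\Gamma}|z_n(Q)|\,1_{\gamma_QA}\Big)^2dm_H\,d\theta(H).
\]
A cluster over $H$ that lies in $\gamma_QA$ contains a point whose coset is $Q\delta$ for some $\delta\in F$. So the inner sum is at most $\sum_{\delta\in F}\hat g_\delta$, where $g_\delta(Q,c,y)=|z_n(Q\delta^{-1})|\,1_{T\setminus E}(t)$. Once $F\subseteq F_n$, condition (C1) allows us to apply \eqref{eq:inactive} to $g_\delta$. By (C3) we get $\int|\hat g_\delta|^2\,dm\le1/n+2^{-n}$.

(2): We may assume $|f|\le1$. For $z\in\C\Gamma$ put $g_z(Q,c,y)=z(Q)f(c,y)$. Then $zv_f$ is $\sum_{\omega\in\Pi}\hat g_z(\omega)$ minus its conditional mean given $x$. Hence $\|zv_f\|^2=\int|\hat g_z|^2\,dm$. For $z=z_n$ this is at most $1/n+2^{-n}$, by \eqref{eq:inactive} and (C3).

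(3): Keep this notation and take $z=1-z_n$, with $n$ beyond the coordinates on which $f$ depends. Let $(Q,c,y)$ have color in $E=E_n$. Its $R_n$-class splits into at most $L_{n-1}$ sets. On each of them $c'_1,\dots,c'_{n-1}$ are fixed, with product $w$ say, and $c'_n$ ranges over $C_n$. The cocycle $\beta$ does not involve $c'_n$, so $f$ is constant on such a set. The sum of $z$ over the cosets in the set is
\[
\sum_{c'_n\in C_n}z\big(Qc_1\cdots c_n(wc'_n)^{-1}\big)=|C_n|^{1/2}\,(zwB_n)(Qc_1\cdots c_n).
\]
The class has at least $|C_n|$ elements. Integrating over $Q$ first in \eqref{eq:basic}, we obtain
\[
\|(1-z_n)v_f\|^2\le L_{n-1}^2\max_{w\in W_{n-1}}\|(1-z_n)wB_n\|_2^2+2^{-n}\le1/n+2^{-n}.\qedhere
\]
\end{proof}

\begin{definition}
Let $K\subseteq T$ be closed. A vector $v$ in a unitary representation of $\Gamma$ is \emph{carried by $K$} if $z_nv\to v$ along every clopen $E\supseteq K$, and $z_nv\to0$ along every clopen $E$ disjoint from $K$.
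\end{definition}

This property is preserved by bounded intertwiners and by enlarging $K$. Note that the elements $z_n$ do not depend on $\sigma$ or $\nu$.

\begin{corollary}\label{cor:carried}
\begin{enumerate}
\item If $f$ is cylindrical and vanishes almost everywhere on the colors outside $K$, then $v_f$ is carried by $K$.
\item If $v\in L^2(\bm{b})$ is carried by $K$, then $v$ is $\mc{F}_E$-measurable for every clopen $E\supseteq K$.
\item For every separable unitary representation of $\Gamma$ there is $r'\in2^\N$ such that no nonzero vector is carried by $2^\N\times\{r'\}$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) restates parts (2) and (3) of Lemma \ref{lem:tests}. For (2), if $\zeta$ is $(E,F)$-local, then along $E$ we have $\langle v,\zeta\rangle=\lim\langle z_nv,\zeta\rangle=\lim\langle v,z_n\zeta\rangle=0$. The same computation shows that vectors carried by disjoint closed sets are orthogonal. So (3) fails for at most countably many $r'$.
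\end{proof}

\begin{proposition}\label{prop:wm}
The space $L^2(\bm{b})\ominus L^2(\bm{a})$ has no nonzero finite dimensional invariant subspace. In particular, if $\bm{a}$ is ergodic, or weakly mixing, then so is $\bm{b}$.
\end{proposition}

\begin{proof}
Let $n\to\infty$ along $\varnothing$, and pick $\alpha_n\in D_n$. No $R$-related pair has level $n$. For $A=A_{\varnothing,F}$ with $F\subseteq F_{n-1}$, the count in Lemma \ref{lem:tail} gives
\[
m(A\cap\alpha_nA)\le\sum_{j\ne n}L_j\max_{\alpha\in D_j}\sum_{\gamma,\delta\in F}\tau(\alpha_n\delta\alpha\gamma^{-1})\le(n+1)|F|^22^{-n}.
\]
Here we used (C2) at $n$ when $j<n$, and (C2) at $j$ when $j>n$. By \eqref{eq:cov}, $\langle\alpha_n\zeta,\zeta\rangle\to0$ for every $(\varnothing,F)$-local $\zeta$. So the unitaries $\alpha_n$ tend weakly to $0$ on $L^2(\bm{b})\ominus L^2(\bm{a})$.
\end{proof}

\section{Proofs of Theorems \ref{thm:main}.(3) and \ref{thm:transfer}}\label{sec:transfer}

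Let $\bm{a}$ be as in Theorem \ref{thm:main}. It is a convex sum of its restrictions $\bm{a}_\infty$ and $\bm{a}_{\mathrm{fin}}$ to the infinite and the finite orbits, where the second may have weight zero. Apply \S\ref{sec:poisson} to $\bm{a}_\infty$. Let $\bm{b}^+(\sigma,\nu)$ be the result of replacing $\bm{a}_\infty$ by $\bm{b}(\sigma,\nu)$ in the convex sum.

By Proposition \ref{prop:weq} and \S\ref{subsec:types}, we may regard $\bm{b}^+$ as a Borel map into $[\bm{a}]$. If $\bm{a}$ is ergodic then $\bm{a}=\bm{a}_\infty$, so Proposition \ref{prop:wm} gives the assertions about ergodicity and weak mixing. By Corollary \ref{cor:carried}.(3) we can fix
\[
K_0=2^\N\times\{r'\}\quad\text{such that no nonzero vector of $L^2(\bm{a})$ is carried by $K_0$.}
\]

\subsection{Unitary equivalence}

\begin{proof}[Proof of Theorem \ref{thm:main}.(3)]
Let $\Lambda$ be trivial and let $Y$ be a point. We show that probability measures $\sigma,\sigma'$ on $K_0$ are equivalent if and only if $\bm{b}^+(\sigma)\cong^{\mc{U}}\bm{b}^+(\sigma')$.

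Suppose that they are equivalent. Multiplication by $(d\sigma/d\sigma')^{1/2}$, evaluated at the color, gives unitaries $L^2(m_H)\to L^2(m'_H)$ that commute with the action of $\Gamma$. The space $L^2(\bm{b}(\sigma))$ is the direct integral over $x$ of the Fock spaces of $L^2(m_{\Gamma_x})$. So we obtain an equivalence of the Koopman representations that fixes the constants.

Conversely, suppose that the Koopman representations are equivalent, but that $\sigma(K)=0<\sigma'(K)$ for some compact $K\subseteq K_0$. For $f=1_K(t)$, the vector $v_f\in L^2(\bm{b}(\sigma'))$ is nonzero and is carried by $K$. So some nonzero $v\in L^2(\bm{b}^+(\sigma))$ is carried by $K$, and hence by $K_0$. Its component in $L^2(\bm{a}_{\mathrm{fin}})$ vanishes by the choice of $K_0$.

Take clopen sets $E^{(j)}$ decreasing to $K$. Almost surely no cluster of $\Pi$ has color in $K$. By Corollary \ref{cor:carried}.(2), for each $j$ the vector $v$ is therefore a function of $x$ and of the sets $\Pi\cap\Omega_{E^{(i)}\setminus E^{(i+1)}}$, $i\ge j$. These sets are independent given $x$. Kolmogorov's zero--one law gives $v\in L^2(\bm{a})$, contrary to the choice of $K_0$. Thus $\sigma'\ll\sigma$, and by symmetry the measures are equivalent.
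\end{proof}

\subsection{Ergodicity of the cocycle}
From now on $\sigma$ is the fair coin measure on $K_0$, and $\bm{b}_\nu=\bm{b}^+(\sigma,\nu)$. The random bits $r_k$ make the cocycle $\beta$ ergodic over every action of $\Gamma$ at once, in the following sense.

\begin{lemma}\label{lem:ergodic}
Let $\Gamma\cc(Z,\eta)$ be any measure preserving action and let $V$ be a standard Borel $\Lambda$-space. Suppose that $\psi:Z\times\mathbf{C}\to V$ is measurable, and that
\[
\psi(\alpha(c',c)u,c')=\beta(c',c)\,\psi(u,c)
\]
for almost every $(u,c)$ and all $c'\approx c$. Then almost every value of $\psi$ is fixed by $\Lambda$.
\end{lemma}

\begin{proof}
Fix $s\in\Lambda$. For $j\in\N$, let $k=k_j(c)$ be the least $k>j$ with $h_{k-1}(c)=e$ and $s_k=s$. It exists almost surely by (C4). The event $\{k_j=k\}$ depends only on $r_i$ and $\varepsilon_i$ for $i<k$.

Define two transformations of $Z\times\mathbf{C}$. The map $\phi_j$ flips the bit $r_k$. The map $\chi_j$ sends $(u,c)$ to $(\alpha(c',c)u,c')$, where $c'$ is obtained from $c$ by changing $c_{3k-1}$ to its other value if $c_{3k-2}=e$, and $c'=c$ otherwise. These are commuting measure preserving involutions.

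Let $G_j$ be the event that $r_k=0$ and the $k$-th pair is $(e,e)$. On $G_j$ we have
\[
\psi\circ\chi_j=\psi,\qquad\psi\circ\phi_j\circ\chi_j=(s\psi)\circ\phi_j .
\]
For a Borel set $B\subseteq V$, put $g=1_B\circ\psi$ and $g'=1_B\circ(s\psi)$. Then
\[
\int_{G_j}|g-g'|\le\|g-g\circ\phi_j\|_{L^1}+\|g'\circ\phi_j-g'\|_{L^1}.
\]
Let $\mc{G}_j$ be the $\sigma$-algebra generated by $u$, $r_1,\dots,r_j$ and $c_1,\dots,c_{3j}$. These $\sigma$-algebras increase to the full one. The map $\phi_j$ fixes every $\mc{G}_j$-measurable function, so the right side tends to $0$. The event $G_j$ has conditional probability $1/6$ given $\mc{G}_j$, so the left side tends to $\frac16\|g-g'\|_{L^1}$. Thus $g=g'$ for every $B$, and $s\psi=\psi$.
\end{proof}

\subsection{Partners}
Let $\nu,\nu'$ be ergodic, and let $\Phi:(x,\Pi)\mapsto(x',\Pi')$ be a factor map from $\bm{b}(\sigma,\nu)$ to $\bm{b}(\sigma,\nu')$. By \eqref{eq:stab}, $\Gamma_{x'}=\Gamma_x$. As $\sigma$ is non-atomic, almost surely the clusters of $\Pi$ have distinct colors, and so do those of $\Pi'$. Call $\omega\in\Pi$ and $\omega'\in\Pi'$ \emph{partners} if they have the same color.

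\begin{lemma}\label{lem:partner}
With positive probability some cluster of $\Pi$ has a partner.
\end{lemma}

\begin{proof}
Let $E$ be clopen, and let $f$ be cylindrical and zero on the colors outside $E$. By Corollary \ref{cor:carried}, the function $v_f\circ\Phi$ is $\mc{F}_E$-measurable, and hence so are its translates. Together with $\Gamma_x$, countably many of these functions determine $\Pi'\cap\Omega_E$. Therefore
\begin{equation}\label{eq:local}
\Pi'\cap\Omega_E\ \text{ is a function of $x$ and $\Pi\cap\Omega_E$.}
\end{equation}
On the other hand, $v_1\circ\Phi$ is nonzero and is carried by $K_0$. So $\Pi'$ is not a function of $x$ alone.

Suppose that almost surely there are no partners. By the Mecke formula, any property that holds for almost every $(x,\Pi)$ also holds for $(x,\Pi\cup\{\omega\})$, for almost every $(x,\Pi)$ and $m_{\Gamma_x}$-almost every $\omega$. Hence $\Pi'(x,\Pi\cup\{\omega\})$ has no cluster with the color of $\omega$. Neither has $\Pi'(x,\Pi)$, since it contains only countably many colors. By \eqref{eq:local}, these two sets agree on $\Omega_E$ for each clopen $E$ that omits the color of $\omega$. So they are equal. The Poincar\'e inequality, applied conditionally on $x$, now shows that $\Pi'$ is a function of $x$. This is a contradiction.
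\end{proof}

Let $Z$ be the probability space of $\bm{b}(\sigma,\nu)$, and let $P=Z\times\mathbf{C}\times Y$ with the product measure. Define a measure preserving equivalence relation $S$ on $P$ by
\[
(u,c,y)\ S\ \big(\alpha(c',c)u,\,c',\,\beta(c',c)y\big)\qquad(c'\approx c).
\]
Let $S_n$ be the subrelation of pairs of level at most $n$. For $p=(u,c,y)$ with $u=(x,\Pi)$, put
\[
\omega(p)=[(\Gamma_x,c,y)]_R,\qquad u^+(p)=(x,\Pi\cup\{\omega(p)\}).
\]
Passing from $p$ to the $S$-related point above translates the pair $(u^+(p),\omega(p))$ by $\alpha(c',c)$. Conversely, off a null set, if the pair of $p_1$ is the $\gamma$-translate of the pair of $p$, then the sequence $c'$ of $p_1$ satisfies $c'\approx c$ and $\alpha(c',c)\in\gamma\Gamma_x$. Thus $p_1Sp$, and $S$-classes correspond to $\Gamma$-orbits of pairs.

By the Mecke formula, the law of $(u^+(p),\omega(p))$ has density $|\omega\cap U_{\{e\}}|$ with respect to the \emph{Campbell measure} $\E\sum_{\omega\in\Pi}\delta_{((x,\Pi),\omega)}$. So these two measures have the same $\Gamma$-invariant null sets.

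Let $A\subseteq P$ be the set of $p$ such that $\omega(p)$ has a partner in $\Phi(u^+(p))$, and call this partner $\omega'(p)$. The set $A$ is $S$-invariant, and it has positive measure by Lemma \ref{lem:partner}.

\begin{lemma}\label{lem:labels}
For almost every $p=(u,c,y)\in A$ and every point $(Q,c^*,y^*)$ of $\omega'(p)$, we have $\varepsilon_k(c^*)=\varepsilon_k(c)$ for all large $k$.
\end{lemma}

\begin{proof}
For $\gamma\in F_{n-1}$, let $A(\gamma,n)$ be the set of $p\in A$ for which $H=\Gamma_x$ satisfies two conditions:
\begin{itemize}
\item $H\cap F_jD_jF_j=\varnothing$ for all $j\ge n$;
\item $\omega'(p)$ contains a point with coset $H\gamma$.
\end{itemize}
By (C2) and Borel--Cantelli, these sets cover almost all of $A$. Fix $A'=A(\gamma,n)$. For $p\in A'$, let $c^*(p)$ be the $\mathbf{C}$-coordinate of a point as in the second condition. It suffices to prove the lemma for $c^*=c^*(p)$.

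\begin{claim}
Let $p,p_1\in A'$ be $S$-related, of level $i$. Then $c^*(p_1)\approx c^*(p)$. If $i\ge n$, then this pair also has level $i$.
\end{claim}

\begin{proof}[Proof of Claim]
Let $\alpha\in D_i$ be the value of the cocycle from $p$ to $p_1$. The cluster $\omega'(p_1)=\alpha\omega'(p)$ contains a point beginning with $(\alpha H\gamma,c^*(p))$ and a point beginning with $(\alpha H\alpha^{-1}\gamma,c^*(p_1))$. So $c^*(p_1)\approx c^*(p)$, say with level $j$, and $\alpha^*=\alpha(c^*(p_1),c^*(p))\in D_j$ satisfies
\[
\alpha^{-1}\gamma\alpha^*\gamma^{-1}\in H .
\]
Suppose that $i\ge n$. By (C1), this element lies in $D_iF_i$ if $j<i$, and in $F_jD_jF_j$ if $j>i$. Both are impossible.
\end{proof}

The $S_{3k-1}$-class of $p$ is the union of three $S_{3k-3}$-classes of equal size, one for each value of the $k$-th pair. We show that, for almost every $p\in A'$ and all large $k$, the set $A'$ meets all three.

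Let $d_j(p)$ be the proportion of $[p]_{S_j}$ that lies in $A'$. This is a reverse martingale, and its limit is positive almost everywhere on $A'$. Let $e_k(p)$ be the average of $|d_{3k-3}-d_{3k-1}|^2$ over $[p]_{S_{3k-1}}$. Martingale differences are orthogonal, so $\sum_k\int e_k\le1$, and thus $e_k\to0$ almost everywhere. If $A'$ misses one of the three classes, then $e_k(p)\ge d_{3k-1}(p)^2/3$. For almost every $p\in A'$ this happens for only finitely many $k$.

For large $k$ we can therefore choose $p_0,p_1,p_2\in A'$, one from each of the three classes, with $p$ among them. Number them so that $\varepsilon_k$ takes the values $0,0,1$. Then $(p_0,p_1)$ has level $3k-2$ and $(p_0,p_2)$ has level $3k-1$. By the Claim, $c^*(p_0)$ and $c^*(p_1)$ differ at $3k-2$ and agree at $3k-1$. By the definition of $\mathbf{C}$, both have the entry $e$ at $3k-1$. Again by the Claim, $c^*(p_2)$ differs from them at $3k-1$. So $\varepsilon_k$ takes the values $0,0,1$ on $c^*(p_0),c^*(p_1),c^*(p_2)$ as well.
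\end{proof}

\subsection{Recovering the marks}

\begin{proof}[Proof of Theorem \ref{thm:transfer}]
A factor map $(Y,\nu)\to(Y,\nu')$ can be applied to the last coordinate of $\tilde\Omega$. This gives a $\Gamma$-equivariant map on clusters that takes $m_H$ to $m'_H$, and hence a factor map $\bm{b}_\nu\to\bm{b}_{\nu'}$. It is an isomorphism if the original map is.

Conversely, by \eqref{eq:stab}, a factor map $\bm{b}_\nu\to\bm{b}_{\nu'}$ restricts to a factor map $\Phi:\bm{b}(\sigma,\nu)\to\bm{b}(\sigma,\nu')$, and an isomorphism restricts to an isomorphism. We use the notation of the previous subsection. For $p=(u,c,y)\in A$ and $(Q,c^*,y^*)\in\omega'(p)$, put
\[
\psi(p)=h_k(c)\,h_k(c^*)^{-1}\,y^*\qquad(k\text{ large}).
\]
The sequences $c$ and $c^*$ have the same color, so by Lemma \ref{lem:labels} the right side is eventually constant. By the definition of $R$, it does not depend on the chosen point of $\omega'(p)$. Off $A$ put $\psi=*$, a new $\Lambda$-fixed point. Translating a cluster does not change the coordinates $c^*,y^*$ of its points. Hence, writing $\alpha=\alpha(c',c)$ and $\beta=\beta(c',c)$,
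\[
\psi(\alpha u,c',\beta y)=\beta\,\psi(u,c,y).
\]

Let $V$ be the standard Borel space of $\nu$-classes of measurable maps $Y\to Y\cup\{*\}$, with the action $(\lambda\varphi)(y)=\lambda\varphi(\lambda^{-1}y)$. Lemma \ref{lem:ergodic} applies to $(u,c)\mapsto\psi_{u,c}=\psi(u,c,\cdot)\in V$. It shows that almost every $\psi_{u,c}$ is $\Lambda$-equivariant. In particular, $\psi_{u,c}$ is an $S$-invariant function of $p$. Since $\nu$ is ergodic, $A=A_0\times Y$ for a set $A_0$ of positive measure.

By the ergodic decomposition theorem \cite[Theorem 3.3]{KM}, there is an invariant Borel set $Y_0\subseteq Y$ such that $\nu'$ is the unique invariant probability measure concentrated on $Y_0$. Almost surely every point of $\tilde\Pi'$ has its last coordinate in $Y_0$. So for almost every $(u,c)\in A_0$, the invariant measure $(\psi_{u,c})_*\nu$ concentrates on $Y_0$ and thus equals $\nu'$. This proves $(Y,\nu')\sqsubseteq(Y,\nu)$.

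Now suppose that $\Phi$ is an isomorphism. We show that $\psi_{u,c}$ is essentially injective for almost every $(u,c)\in A_0$. Apply the construction to $\Phi^{-1}$. This gives a space $P'$ and a map $\psi'$ on it. Let $\Theta(u',c',y')=\psi'_{u',c'}$. This is an $S$-invariant function on $P'$ whose values are equivariant maps.

For $p\in A$, write $\Phi(u^+(p))=(x',\Pi')$ and choose $(\Gamma_x\gamma,c^*,y^*)\in\omega'(p)$. Put
\[
p^*=\big(\gamma^{-1}(x',\Pi'\setminus\{\omega'(p)\}),\,c^*,\,y^*\big)\in P'.
\]
The pair attached to $p^*$ is the $\gamma^{-1}$-translate of $(\Phi(u^+(p)),\omega'(p))$. So the $S$-class of $p^*$ depends only on the $S$-class of $p$. Passing to partners preserves the Campbell measures wherever it is defined, so $p^*$ almost surely avoids any given null subset of $P'$.

Thus $p\mapsto\Theta(p^*)$ is a well defined $S$-invariant function on $A$, which we extend by a constant to $P$. Apply Lemma \ref{lem:ergodic} to its sections over $Y$, with $\Lambda$ now acting only on the variable $y$. As $\nu$ is ergodic, $\Theta(p^*)=\varphi_{u,c}$ does not depend on $y$.

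We evaluate classes of maps by means of a fixed jointly Borel choice of representatives. The partner of $\omega(p^*)$ is a translate of $\omega(p)$. So almost everywhere on $A$ we have $\varphi_{u,c}(y^*)=\psi'(p^*)\in\Lambda y$, and also $\psi_{u,c}(y)\in\Lambda y^*$. Hence, for almost every $(u,c)\in A_0$, the equivariant map $\chi=\varphi_{u,c}\circ\psi_{u,c}$ satisfies $\chi(y)\in\Lambda y$ for almost every $y$.

Partition $Y$ into sets $Y_\lambda$ on which $\chi(y)=\lambda y$. The invariant measure $\chi_*\nu$ has density $\sum_\lambda1_{\lambda Y_\lambda}$ with respect to $\nu$, and by ergodicity this density equals $1$. So the sets $\lambda Y_\lambda$ are essentially disjoint. Then $\chi$ is essentially injective, and so is $\psi_{u,c}$. Thus $(Y,\nu)\cong(Y,\nu')$.
\end{proof}

\section{Locally finite groups and the proof of Theorem \ref{thm:main}}\label{sec:lf}

\subsection{Coding countable structures}
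Let $I=2^\N$ with the fair coin measure. Let $\Delta=\bigcup_n\mathrm{Sym}(2^n)$, where $\mathrm{Sym}(2^n)$ acts on the first $n$ bits of a point of $I$. Let $\mc{L}$ be a countable relational language. For $R\in\mc{L}$ of arity $n\ge1$, let $\Delta_R$ be the group of locally constant maps $I^n\to\Delta$. Put
\[
\Lambda_{\mc{L}}=\Big(\bigoplus_{R\in\mc{L}}\Delta_R\Big)\rtimes\Delta ,
\]
where $\Delta$ acts through its diagonal action on $I^n$. Finitely many elements of this group involve only finitely many symbols and finitely many bits, so the group is locally finite.

Let $\mc{M}$ be a countable $\mc{L}$-structure. Let $Y(\mc{M})$ be the product of copies of $I$, with a coordinate $u_v$ for each element $v$, and a coordinate $z_{R,\bar v}$ for each $R\in\mc{L}$ and each tuple $\bar v\in R^{\mc{M}}$. An element of $\Delta$ acts on all the $u_v$ and fixes the other coordinates. An element $\varphi\in\Delta_R$ replaces each $z_{R,\bar v}$ by $\varphi(u_{\bar v})z_{R,\bar v}$ and fixes the other coordinates. This defines a measure preserving action of $\Lambda_{\mc{L}}$.

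The group $\Delta$ contains the finitary permutations of the bit positions. By the Hewitt--Savage law it therefore acts ergodically on each countable power of $I$. The subgroup $\Delta\le\Lambda_{\mc{L}}$ and the copies of $\Delta$ formed by the constant maps in the groups $\Delta_R$ act on disjoint blocks of coordinates. Hence $Y(\mc{M})$ is ergodic.

\begin{lemma}\label{lem:structures}
Each injective homomorphism $\mc{M}'\to\mc{M}$ induces a factor map $Y(\mc{M})\to Y(\mc{M}')$. Conversely, for each factor map $\Psi:Y(\mc{M})\to Y(\mc{M}')$ there is a unique injective homomorphism $\iota:\mc{M}'\to\mc{M}$ with $u_v\circ\Psi=u_{\iota(v)}$ for all $v$. If $\Psi$ is an isomorphism, then so is $\iota$.
\end{lemma}

\begin{proof}
For the first statement, take the coordinate projection.

For the converse, we first show that every $\Delta$-equivariant measurable map $f:I^V\to I$, with $V$ countable, is a coordinate projection. View $u\in I^V$ as a sequence $u(0),u(1),\dots$ in the ring $(\Z/2)^V$. By Hewitt--Savage and equivariance under permutations of the bit positions, $f(u)(n)=g(u(n))$ for a single function $g$. Now use the elements of $\Delta$ that replace the bit $i_0$ by $i_0+i_1$, by $i_0+i_1i_2$, and by $i_0+1$. The first gives $g(p+q)=g(p)+g(q)$ almost everywhere. So $g(p)=\sum_{v\in F}p_v$ almost everywhere, for some finite $F\subseteq V$. The second shows that this continuous function is multiplicative, so $|F|\le1$. The third shows that $F\ne\varnothing$.

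Each coordinate of $\Psi$ is equivariant for one of the copies of $\Delta$ described above and invariant under the others. So it depends only on the corresponding block of coordinates, and it is a coordinate projection. Thus $u_v\circ\Psi=u_{\iota(v)}$ for a unique map $\iota$. This map is injective, because $\Psi$ preserves measure.

Similarly, for $\bar v\in R^{\mc{M}'}$ we have $z_{R,\bar v}\circ\Psi=z_{R,\bar w}$ for some $\bar w\in R^{\mc{M}}$. Equivariance gives $\varphi(u_{\bar w})z_{R,\bar w}=\varphi(u_{\iota(\bar v)})z_{R,\bar w}$ for all $\varphi\in\Delta_R$. Letting $\varphi$ flip the first bit exactly on a given clopen set, we find that $u_{\bar w}=u_{\iota(\bar v)}$ almost surely. Hence $\iota(\bar v)=\bar w\in R^{\mc{M}}$. The last statement of the lemma follows from uniqueness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}.(2)]
Embeddability between graphs on $\N$ is a complete analytic quasi-order, by Louveau and Rosendal \cite{LR}. Regard a graph as a structure with two relations, adjacency and its complement. Embeddings are then the same as injective homomorphisms. By Lemma \ref{lem:structures}, $\mc{M}'$ embeds in $\mc{M}$ if and only if $Y(\mc{M}')\sqsubseteq Y(\mc{M})$.

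The actions $Y(\mc{M})$ form a Borel family of ergodic measures on the space of pairs $(\mc{M},y)$ with $y\in Y(\mc{M})$. By Theorem \ref{thm:transfer}, every analytic quasi-order is Borel reducible to $\sqsubseteq$ on $[\bm{a}]$. If the quasi-order is an equivalence relation, the same map reduces it to $\cong^w$.
\end{proof}

\subsection{Coding measure classes}
A \emph{measured structure} is a pair $(\mc{M},\varsigma)$, where $\mc{M}$ is an $\mc{L}$-structure on $\N$ and $\varsigma$ is a Borel probability measure on the subsets of $\N$. Two measured structures are \emph{equivalent} if some isomorphism $\mc{M}\to\mc{M}'$ takes $\varsigma$ to a measure equivalent to $\varsigma'$. The following is proved in Appendix \ref{app}.

\begin{proposition}\label{prop:measured}
There is a countable relational language $\mc{L}$ such that every orbit equivalence relation is Borel reducible to equivalence of measured $\mc{L}$-structures.
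\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}.(1)]
By Theorem \ref{thm:transfer} and Proposition \ref{prop:measured}, it suffices to reduce equivalence of measured structures to isomorphism of ergodic actions of a locally finite group.

Form $\mc{L}^+$ by adding to $\mc{L}$ unary symbols $O,P_0,P_1,\dots$ and a binary symbol $J$. The group $S_{\mathrm{fin}}$ of finitary permutations of $\N$ acts on $\Lambda_{\mc{L}^+}$ by permuting the summands $\Delta_{P_i}$. The group $\Lambda=\Lambda_{\mc{L}^+}\rtimes S_{\mathrm{fin}}$ is locally finite.

Given $(\mc{M},\varsigma)$, let $\Xi$ be a Poisson process on $\N\times2^\N\times(0,\infty)$ whose intensity is the product of counting measure, $\varsigma$ and Lebesgue measure. Extend $\mc{M}$ to an $\mc{L}^+$-structure $\mc{M}_\Xi$ on $\N\sqcup\Xi$ as follows. The symbol $O$ names $\N$. The symbol $P_i$ names the points of $\Xi$ of the form $(i,\xi,s)$. The symbol $J$ relates $(i,\xi,s)$ to the elements of the set $\xi$.

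Consider pairs $(\Xi,y)$, where $y$ is a random point of $Y(\mc{M}_\Xi)$. The group $\Lambda_{\mc{L}^+}$ acts on $y$. The group $S_{\mathrm{fin}}$ acts on the first coordinates of the points of $\Xi$, carrying the coordinates of $y$ along. This gives a measure preserving action $Y(\mc{M},\varsigma)$ of $\Lambda$. Its $\Lambda_{\mc{L}^+}$-ergodic components are the spaces $Y(\mc{M}_\Xi)$. So it is $\Lambda$-ergodic, by Hewitt--Savage. Listing the points of each $P_i$ in order of increasing $s$ presents these actions as a Borel family of measures on one standard Borel $\Lambda$-space.

If $\varsigma'=h\varsigma$ with $h>0$, then the map $(i,\xi,s)\mapsto(i,\xi,s/h(\xi))$ takes the first intensity to the second. It induces an isomorphism $Y(\mc{M},\varsigma)\cong Y(\mc{M},\varsigma')$. It follows that equivalent measured structures give isomorphic actions.

Conversely, let $\Psi:Y(\mc{M},\varsigma)\to Y(\mc{M}',\varsigma')$ be an isomorphism. It maps almost every component $Y(\mc{M}_\Xi)$ isomorphically onto a component $Y(\mc{M}'_{\Xi'})$. Lemma \ref{lem:structures} gives isomorphisms $\iota_\Xi:\mc{M}'_{\Xi'}\to\mc{M}_\Xi$. For $v,w\in\N$ the event $\{u_v\circ\Psi=u_w\}$ is $\Lambda$-invariant. So the restriction of $\iota_\Xi$ to $\N$ is almost surely one fixed isomorphism $\iota:\mc{M}'\to\mc{M}$.

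Since $\iota_\Xi$ preserves $J$, the map $\iota$ takes the collection of sets $\xi$ occurring in $\Xi'$ onto the collection of those occurring in $\Xi$. A Borel set is $\varsigma$-null exactly when it almost surely contains no $\xi$ occurring in $\Xi$, and likewise for $\varsigma'$. Hence $\iota_*\varsigma'$ is equivalent to $\varsigma$.
\end{proof}

\section{Actions with finite orbits}\label{sec:finite}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
All actions in $[\bm{a}]$ have the same type $\theta$, which concentrates on subgroups of finite index. We may take $X=2^\N$. For $\bm{b}\in[\bm{a}]$, disintegrate $\mu=\int\mu_H\,d\theta$ over the stabilizer map of $\bm{b}$. Let $\varphi^{\bm{b}}_k(H)$ be the total mass of the $k$ largest atoms of $\mu_H$.

This number is the limit in $n$ of the sum of the $k$ largest values $\mu_H(B)$, where $B$ ranges over the cylinders of length $n$. The function $H\mapsto\mu_H(B)$ is the density, with respect to $\theta$, of the image of $\mu|B$ under the stabilizer map. Hence $\bm{b}\mapsto(\varphi^{\bm{b}}_k)_k\in L^1(\theta)^\N$ is Borel. By \eqref{eq:stab}, $\bm{b}'\sqsubseteq\bm{b}$ implies $\varphi_k^{\bm{b}}\le\varphi_k^{\bm{b}'}$. So this sequence is an invariant of weak isomorphism.

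It also determines $\bm{b}$ up to isomorphism. Fix a Borel transversal for the conjugacy classes of finite index subgroups, which are finite. Let $X_0$ be a Borel transversal for the orbits of $\bm{b}$, consisting of points whose stabilizers lie in the first transversal. Then $\bm{b}$ is isomorphic to the action on $\{(x,\gamma\Gamma_x):x\in X_0,\ \gamma\in\Gamma\}$. So it is determined by the measure space $X_0$ together with its map to $\Sub(\Gamma)$.

Let $N(H)$ be the normalizer of $H$. The group $N(H)/H$ acts freely on the fiber over $H$ and preserves $\mu_H$. So, for $H$ in the transversal, $\mu_H$ consists of $[N(H):H]$ copies of $\mu_H|X_0$. The total mass and the atoms of $\mu_H|X_0$ are therefore determined by $H$ and $(\varphi_k^{\bm{b}}(H))_k$. By Rokhlin's classification of measurable partitions \cite{Rok}, these data determine $X_0$ up to isomorphism over $\Sub(\Gamma)$. Hence $\cong$ and $\cong^w$ coincide on $[\bm{a}]$ and are smooth.

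Finally, because the orbits are finite, $L^2(\bm{b})$ embeds equivariantly in the $L^2$-space of the orbit equivalence relation of $\bm{b}$. The trace of that relation restricts to $\tau$ on $\Gamma$. So the functions of mean zero form a normal module over the fixed finite von Neumann algebra $M$. Separable normal $M$-modules are classified by their center-valued dimension, an extended nonnegative function on the spectrum of the center.

This dimension is a Borel function of $\bm{b}$. To compute it, fix a total sequence of functions of mean zero, and project each one orthogonally to the invariant subspace generated by its predecessors. The resulting vectors define normal functionals on $M$. The dimension is the sum of the center-valued traces of their support projections. Hence $\cong^{\mc{U}}$ is smooth on $[\bm{a}]$.
\end{proof}

\appendix

\section{Measured structures and Polish group actions}\label{app}

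We prove Proposition \ref{prop:measured}. The notation here is independent of that in the preceding sections. The method is an approximate back-and-forth argument, of the kind used for the Gurari\u{\i} space by Kubi\'s and Solecki \cite{KuS} and for metric Fra\"{\i}ss\'e limits by Ben Yaacov \cite{BY}.

Every Borel action of a Polish group is Borel isomorphic to a continuous action on a Polish space \cite[5.2.1]{BeK}. So let $G$ act continuously on a Polish space $P$. Fix a basis $U_0=P,U_1,U_2,\dots$ of $P$, and a compatible right-invariant metric $d<1/16$ on $G$.

A \emph{weighted set} is a countable set $W$ with weights $\epsilon_w\in\{4^{-n}:n\ge2\}$. For $x\in2^W=(\Z/2)^W$, put $|x|=\sum_{x(w)=1}\epsilon_w$. If $W\subseteq W'$, we regard $2^W$ as a subgroup of $2^{W'}$ by extending by zero.

\subsection{Charts}
Fix $p\in P$. A \emph{chart over $p$} is a tuple $B=(W,J,C,f,(D_j)_{j\in J})$ with the following properties.
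\begin{itemize}
\item $W$ is a finite weighted set, and $J$ is a finite set with labels $i(j)\in\N$.
\item $C$ is a nonempty subset of $2^W$, and $D_j\subseteq C$.
\item $f:C\to G$ satisfies $d(f(x),f(y))<|x+y|$ for $x\ne y$.
\item $f(x)p\in U_{i(j)}$ for $x\in D_j$.
\end{itemize}
An \emph{embedding} $\phi:B\to B'$ consists of a vector $t\in2^{W'}$ and injections $W\to W'$ and $J\to J'$ that preserve weights and labels. Treat the injections as inclusions, and write $\phi(x)=x+t$ and $\pi(y)=(y+t)|_W$. We require
\[
\phi(C)\subseteq C',\quad\pi(C')\subseteq C,\quad\phi(D_j)\subseteq D'_j,\quad\pi(D'_j)\subseteq D_j\quad(j\in J).
\]
Embeddings compose, and their vectors add. The \emph{defect} of $\phi$ is $\max_{x\in C}d(f'(\phi x),f(x))$, and $\phi$ is \emph{exact} if its defect is zero. An \emph{inclusion} of charts is an exact embedding with $t=0$ whose injections are inclusions.

\begin{lemma}\label{lem:amalg}
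Let $B\to B_1$ be an inclusion and let $B\to B_2$ be an exact embedding. Then there are an inclusion $B_1\to B_3$ and an exact embedding $B_2\to B_3$ that make the square commute. The values of $f_3$ are those of $f_1$ and $f_2$.
\end{lemma}

\begin{proof}
After translating and renaming $B_2$, we may assume that both maps are inclusions, with $W_1\cap W_2=W$ and $J_1\cap J_2=J$. Then $C_1\cap C_2=C$. Form $B_3$ by taking the unions of the corresponding components of $B_1$ and $B_2$. For $x\in C_1$ and $y\in C_2$, the restrictions $x_0,y_0$ to $W$ lie in $C$, and
\[
|x+y|=|x+x_0|+|x_0+y_0|+|y_0+y|.
\]
So $f_1\cup f_2$ satisfies the strict Lipschitz condition. Restriction to $W_1$ fixes $C_1$, maps $C_2$ into $C$, and maps $D_{2,j}$ into $D_j$ for $j\in J$. Hence $B_1\to B_3$ is an inclusion, and by symmetry so is $B_2\to B_3$.
\end{proof}

Let $Q\subseteq G$ be countable and dense. Consider a sequence of inclusions $B_0\to B_1\to\cdots$ of $Q$-valued charts, with $W_0=J_0=\varnothing$. Call it \emph{$Q$-rich} if, for every exact embedding $\phi$ of some $B_n$ into a $Q$-valued chart $B'$, there is an exact $\phi':B'\to B_m$, with $m>n$, such that $\phi'\phi$ is the inclusion.

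There are countably many codes for triples $(n,\phi,B')$. List them so that each occurs infinitely often. At step $k$, check whether the $k$-th code describes an exact embedding of some $B_n$, $n\le k$, into a chart over $p$. If it does, amalgamate it with $B_k$ by Lemma \ref{lem:amalg}; otherwise put $B_{k+1}=B_k$. Being a chart over $p$ is an open condition on $p$. So this produces a $Q$-rich sequence that depends on $p$ in a Borel way.

\begin{lemma}\label{lem:back}
Let $(B_n)$ be $Q$-rich, and let $\phi:B_n\to B'$ be an embedding into any chart over $p$. Suppose that its defect is less than $\epsilon=4^{-k}$, where $k\ge2$. For every $\delta>0$ there are $m>n$ and an embedding $\phi':B'\to B_m$ of defect less than $\delta$, such that $\phi'\phi$ is the inclusion on $W_n$ and $J_n$ and has a vector of norm $\epsilon$.
\end{lemma}

\begin{proof}
Add to $W'$ a new element $w$ of weight $\epsilon$. Define $B''$ by
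\[
C''=C'\cup(\phi(C_n)+1_w),\qquad D''_j=D'_j\cup(\phi(D_{n,j})+1_w)\quad(j\in J_n),
\]
and $D''_j=D'_j$ for the other $j\in J'$. Put $f''=f'$ on $C'$ and $f''(\phi x+1_w)=f_n(x)$. For $x\in C_n$ and $y\in C'$ we have $d(f_n(x),f'(y))<\epsilon+|\phi x+y|$, so $B''$ is a chart. Moreover $B'\to B''$ is an inclusion, and $\phi+1_w:B_n\to B''$ is exact.

The conditions on $f''$ are open. So we can move its values on $C'$ by less than $\delta$ to obtain a $Q$-valued chart. The embedding $\phi+1_w$ remains exact. Apply richness to it, and let $\phi'$ be the restriction to $B'$ of the resulting embedding $B''\to B_m$.
\end{proof}

\subsection{The limit structure}
Given a rich sequence, let $W,J,C,f,D_j$ be the unions of its components. The sets $W$ and $J$ are infinite, by richness. The group $\mathbb{A}=\{x\in2^W:|x|<\infty\}$ is complete and separable for the metric $|x+y|$. A bar denotes closure in $\mathbb{A}$. We need two observations.

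First, $\ol{D_j}$ is the intersection of $\mathbb{A}$ with the closure of $D_j$ in the product topology. Indeed, let $x$ lie in this intersection and let $j\in J_n$. Then $x|_{W_n}$ is the restriction of a point of $D_j$, so it lies in $D_{n,j}$. These restrictions converge to $x$ in $\mathbb{A}$.

Second,
\begin{equation}\label{eq:open}
O_i:=\{x\in C:f(x)p\in U_i\}=\bigcup_{i(j)=i}D_j .
\end{equation}
To see this, let $x\in O_i\cap C_n$. Extend $B_n$ by a new index $j$ with label $i$ and $D_j=\{x\}$, and apply richness.

We now define a structure $\mc{M}$ on $(W\times2)\sqcup J$. It has the following relations.
\begin{itemize}
\item For each weight, the set of all $(w,b)$ such that $w$ has that weight.
\item For each label, the set of all $j$ with that label.
\item The symmetric relation that pairs $(w,0)$ with $(w,1)$.
\item For each $n\ge1$, the set of all $(j,(w_1,b_1),\dots,(w_n,b_n))$ such that some $x\in D_j$ has $x(w_l)=b_l$ for every $l$.
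\end{itemize}
Let $\varsigma$ be the law of the random set $\{(w,\xi_w):w\in W\}$, where the bits $\xi_w$ are independent and $\xi_w=0$ with probability $\frac12+\sqrt{\epsilon_w}$.

By Kakutani's theorem \cite{Ka}, two products of Bernoulli measures with parameters in $[\frac14,\frac34]$ are equivalent if and only if the differences of the parameters are square summable. Hence the translate of $\varsigma$ by $t\in2^W$ is equivalent to $\varsigma$ exactly when $t\in\mathbb{A}$.

Consider two rich sequences. A bijection between their structures that preserves the first three kinds of relations identifies $W$ with $W'$ and $J$ with $J'$, preserving weights and labels. It then has the form $(w,b)\mapsto(w,b+t(w))$ for some $t\in2^W$. The relations of the fourth kind record exactly the product closures of the sets $D_j$. By the first observation, the two measured structures are therefore equivalent if and only if, under some such identification, there is $t\in\mathbb{A}$ with
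\begin{equation}\label{eq:translate}
\ol{D_j}+t=\ol{D'_j}\quad\text{for all }j\in J.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:measured}]
Assign to $p$ the measured structure of the $Q$-rich sequence constructed above, with its universe enumerated by $\N$ in order of appearance. This assignment is Borel. Let $(B_n)$ and $(B'_n)$ be the sequences assigned to $p$ and $p'$.

Suppose that $p'=gp$. Multiplying the values of $f'$ by $g$ on the right turns $(B'_n)$ into a $Qg$-rich sequence over $p$, with the same measured structure. The unique embedding $\phi_0:B_0\to B'_0$ has defect less than $4^{-2}$. Apply Lemma \ref{lem:back} alternately to the two sequences. We obtain embeddings $\phi_k$, going back and forth between later and later terms, such that $\phi_k$ has defect less than $4^{-k-2}$. Each $\phi_{k+1}\phi_k$ is the inclusion on the index sets and has a vector of norm $4^{-k-2}$.

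The injections combine to identify $W$ with $W'$ and $J$ with $J'$. The vectors $t_k$ of the $\phi_k$ satisfy $|t_k+t_{k+1}|=4^{-k-2}$, so they converge to some $t\in\mathbb{A}$. If $x\in D_j$, then $x+t_k\in D'_j$ for all large even $k$, and so $x+t\in\ol{D'_j}$. The odd indices give the reverse inclusion. Thus \eqref{eq:translate} holds.

Conversely, assume \eqref{eq:translate}. By \eqref{eq:open} we have $\ol{O_i}+t=\ol{O'_i}$ for all $i$, and in particular $\ol C+t=\ol{C'}$. The maps $f$ and $f'$ are continuous and $G$ is completely metrizable. So they extend continuously to dense $G_\delta$ subsets of $\ol C$ and $\ol{C'}$, by \cite[3.8]{Ke95}. By the Baire category theorem there is $x$ for which both $f(x)$ and $f'(x+t)$ are defined.

If $f(x)p\in U_i$, then $x\in\ol{O_i}$. Hence $x+t\in\ol{O'_i}$, and $f'(x+t)p'$ lies in the closure of $U_i$. As this holds for every basic neighborhood of $f(x)p$, we get $f(x)p=f'(x+t)p'$. So $p$ and $p'$ lie in the same orbit.
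\end{proof}

\end{document}
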